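\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,booktabs,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}

\title{Counting minimally rigid graphs with multi-indices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, for every $d\ge2$, the asymptotic number of labelled graphs that are minimally rigid in $\R^d$. No combinatorial description of these graphs is known for $d\ge3$, but we show that almost every graph obeying Maxwell's counting rule is one of them. We also prove that a random $2d$-regular graph is rigid in $\R^d$ with high probability, as conjectured by Krivelevich, Lew and Michaeli. In the notation used for Feynman diagrams by Bruned and Hou, we replace graphs by multi-indices and extract subgraphs at the level of monomials. The passage from counting to rigidity rests on a deterministic result: a circuit of the rigidity matroid with few short cycles has few degrees of freedom. We work out the cases $d=2,3$ as an example.
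\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Some history on Maxwell's rule}

Place the vertices of a graph at generic points of $\R^d$ and regard its edges as bars of fixed length. The graph is \emph{rigid} if this structure has no motions other than isometries, and \emph{minimally rigid} if moreover no edge can be spared. Put $\tau=\binom{d+1}{2}$ and
\begin{equation}\label{eq:deg}
\deg G:=d|V(G)|-|E(G)|-\tau .
\end{equation}
By an observation going back to Maxwell \cite{Max}, a minimally rigid graph on at least $d$ vertices has degree $0$, and its subgraphs on at least $d$ vertices have non-negative degree. We call a graph with these two properties a \emph{Maxwell graph}. For $d=1$ both classes consist of the trees, which are counted by Cayley's formula. For $d=2$ they coincide by the theorem of Pollaczek-Geiringer and Laman \cite{PG,Lam}. For $d\ge3$ they differ, and describing the rigid graphs is the central open problem of the subject \cite{GSS}.

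Minimally rigid graphs with few vertices have been listed by computer, see for instance \cite{CGG}. To our knowledge, no asymptotic formula for their number was known in any dimension $d\ge2$, and for $d\ge3$ it was not known what proportion of Maxwell graphs are rigid.

The closest earlier results concern random graphs. In the plane, where Laman's theorem is available, random $4$-regular graphs are rigid \cite{JSS}, and the giant rigid component of $G(n,c/n)$ appears at the threshold for $2$-orientability \cite{KMT,CSW,FR}. In general dimension, Lew, Nevo, Peled and Raz \cite{LNPR} found the threshold for rigidity of $G(n,p)$, and Vill\'anyi \cite{Vil} proved that $d(d+1)$-connected graphs are rigid. Krivelevich, Lew and Michaeli conjectured that random $r$-regular graphs are rigid as soon as $r\ge2d$. They proved this for $r\ge Cd\log d$ \cite{KLM1} and later for $r\ge Cd$ \cite{KLM2}, with large constants $C$. Peled \cite{Pel} used local weak limits to compute the rank of the rigidity matrix of sparse random graphs, regular ones included, up to an error $o(n)$. For $d\ge3$, all these results either need many more edges than Maxwell's rule asks for, or leave $o(n)$ degrees of freedom undecided. To count minimally rigid graphs one needs the exact rank of a graph that has no spare edge.

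\subsection{Results and the role of multi-indices}

Fix $d\ge2$ for the whole paper and let
\[
Q(t):=\sum_{k>d}\frac{t^k}{k!}.
\]
The function $tQ'(t)/Q(t)$ increases from $d+1$ to $\infty$ on $(0,\infty)$. Let $\lambda$ be the point at which it equals $2d$, and put
\[
\sigma:=\frac{\lambda}{2d},\qquad \theta:=d-\frac\lambda2=d(1-\sigma).
\]
We shall see that $0<\theta<1$. Write $I_n$ for the number of minimally rigid graphs on $[n]=\{1,\dots,n\}$ and $M_n$ for the number of Maxwell graphs on $[n]$.

\begin{theorem}\label{thm:count}
As $n\to\infty$,
\[
I_n\sim M_n\sim A_d\,c_d^{\,n}\,n^{dn-\tau-1/2},
\]
where
\[
c_d=\frac{e^{-\lambda/2}}{(d-1)!\,\theta},\qquad
A_d=\frac{\lambda^{\tau-1/2}}{\sqrt\pi}\exp\Big(-d(d+1)+\frac{(d+2)\theta}{2}-\frac{\theta^2}{4}\Big).
\]
In particular, the proportion of Maxwell graphs that are rigid in $\R^d$ tends to $1$.
\end{theorem}

We write \emph{whp} for ``with probability tending to $1$ as $n\to\infty$''.

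\begin{theorem}\label{thm:regular}
For every fixed $r\ge2d$, a uniform $r$-regular graph on $[n]$, with $rn$ even, is whp rigid in $\R^d$.
\end{theorem}

The bound $2d$ is optimal, since for $r<2d$ there are too few edges.

We write the configuration model in notation from the work of Bruned and Hou \cite{BH} on renormalisation. They send a Feynman diagram to the monomial $\prod_vz_{k(v)}$ that records the arities of its vertices, called its multi-index. The degree that detects divergences depends only on this monomial. Their main observation is that, after summing over all pairings of half-edges, subdiagrams can be extracted from the monomial itself, with no reference to individual diagrams.

For a kernel of order $-1$ their degree is $d(|V|-1)-|E|$, which is \eqref{eq:deg} up to a constant. Maxwell's rule is thus a power counting condition, and we can look for the subgraphs that violate or nearly violate it on multi-indices. A multi-index does not determine rigidity (Section~\ref{sec:banana}). For the multi-indices that govern our count, however, we prove that almost all simple pairings are rigid. After the vertices of arity $d$ have been peeled off, the enumeration then reduces to a sum of inverse symmetry factors of monomials.

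\subsection{Overview of the proof}

Consider a random graph with about $dn$ edges and all arities at least $d+1$. We show that whp it is either independent or rigid. When its degree is $0$, each alternative means that it is minimally rigid. If the graph is dependent, it contains a circuit $H$, and we argue in four steps.
\begin{itemize}
\item The circuit has few short cycles, and this forces $\deg H=o(n)$ (Theorem~\ref{thm:circuit}). This step takes the place of Laman's theorem and is the main new geometric ingredient.
\item Computations on the multi-index show that a subgraph like $H$ must contain almost all the edges (Proposition~\ref{prop:spanning}).
\item By double counting, the distance between almost every pair of vertices is then locked, so there is a rigid cluster with $n-o(n)$ vertices.
\item The rest of the graph consists of cycles, and the cluster absorbs them (Proposition~\ref{prop:absorb}).
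\end{itemize}

The paper is organised as follows. Section~\ref{sec:frameworks} recalls the rigidity matroid and bounds the degree of a circuit. Section~\ref{sec:multi} introduces multi-indices, proves the extraction formula and attaches a potential to a limiting multi-index. In Section~\ref{sec:rigidity} we combine these tools and prove the two theorems. Section~\ref{sec:example} treats dimensions $2$ and $3$.

\section{Frameworks and circuits}\label{sec:frameworks}

In this section we fix the vocabulary of rigidity and prove the deterministic estimate on circuits.

\subsection{The rigidity matroid}

Graphs are finite and simple. The \emph{arity} $k(v)$ of a vertex is the number of edges at $v$. For a vertex set $X$, we write $e(X)$ for the number of edges inside $X$ and $\partial X$ for the number of edges with exactly one end in $X$.

Let $p:V\to\R^d$ be generic, that is, with coordinates algebraically independent over $\mathbb Q$. Each pair of vertices defines a linear form on $(\R^d)^V$,
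\[
R_{vw}(u):=\langle p_w-p_v,\,u_w-u_v\rangle .
\]
Which sets of these forms are linearly independent does not depend on $p$. We use the following terms for a graph $G$ on $V$.
\begin{itemize}
\item $G$ is \emph{independent} if the forms of its edges are. A \emph{circuit} is a minimal dependent graph.
\item A \emph{flex} is a vector $u$ annihilated by the forms of all edges. A \emph{stress} is a family $(\omega_{vw})_{vw\in E(G)}$ with $\sum\omega_{vw}R_{vw}=0$. Equivalently, $\sum_{w\sim v}\omega_{vw}(p_w-p_v)=0$ for every $v$.
\item The \emph{closure} of $G$ is the set of pairs whose form is spanned by the forms of the edges.
\item A \emph{cluster} is a vertex set all of whose pairs are in the closure. The graph is rigid if and only if $V$ is a cluster \cite{AR}.
\end{itemize}
If a rigid graph has all its edges in the closure of $G$, its vertex set is a cluster of $G$. We need three classical facts \cite{AR,TW,GSS}.
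\begin{itemize}
\item[(R1)] On $n\ge d$ vertices, the forms $R_{vw}$ span a space of dimension $dn-\tau$.
\item[(R2)] Adding a vertex of arity at most $d$ preserves independence. Adding a vertex of arity $d$ preserves rigidity.
\item[(R3)] Rigidity is preserved if one deletes an edge and adds a vertex joined to its two ends and to $d-1$ other vertices.
\end{itemize}
Hence a circuit $H$ has all arities at least $d+1$ and has at most $d|V(H)|$ edges. Its stress is unique up to a scalar and vanishes on no edge.

\subsection{Degree of a circuit}

Let $H$ be a circuit on $V$ with stress $\omega\neq0$. Put $\bar\omega_v:=\sum_{w\sim v}|\omega_{vw}|$ and consider the Euclidean space
\[
K:=\Big\{f\in\R^V:\ \sum_{w\sim v}\omega_{vw}(f_w-f_v)=0\ \text{ for all }v\Big\},\qquad \|f\|^2:=\sum_v\bar\omega_vf_v^2 .
\]
The first lemma is known from the theory of global rigidity \cite{Con,GHT}.

\begin{lemma}\label{lem:kernel}
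The $d$ coordinates of any flex of $H$ belong to $K$.
\end{lemma}

\begin{proof}
The rank of the forms of $H$ is constant near the generic point $p$, so $\omega$ extends to a stress depending smoothly on the placement. Let $u$ be a flex at $p$. Differentiate the identity $\sum\omega_{vw}R_{vw}(u)=0$ with respect to the placement in a direction $h$, keeping $u$ fixed. The terms containing a derivative of $\omega$ vanish because $u$ is a flex. We obtain $\sum\omega_{vw}\langle h_w-h_v,u_w-u_v\rangle=0$ for every $h$, which is the claim.
\end{proof}

On a tree, the Wronskian of two square-summable eigenfunctions vanishes; see \cite{Sal} for related constraints on spectral atoms. The next lemma is a finite version of this fact. It needs no control on the sizes of the $\omega_{vw}$.

\begin{lemma}\label{lem:wronskian}
If the edge $vw$ lies on no cycle of length less than $g$, then for all $f,h\in K$,
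\[
|\omega_{vw}|\,|f_vh_w-f_wh_v|\le\|f\|\,\|h\|/g .
\]
\end{lemma}

\begin{proof}
The function $W_{xy}:=\omega_{xy}(f_xh_y-f_yh_x)$ is antisymmetric and
\[
\sum_{y\sim x}W_{xy}=f_x\sum_{y\sim x}\omega_{xy}(h_y-h_x)-h_x\sum_{y\sim x}\omega_{xy}(f_y-f_x)=0 .
\]
It is therefore a positive combination of unit flows around cycles, each of which follows the direction of $W$ on all its edges. The cycles through $vw$ have total weight $|W_{vw}|$ and length at least $g$. By the Cauchy--Schwarz inequality,
\[
g|W_{vw}|\le\sum_{xy\in E(H)}|W_{xy}|\le\sum_x\sum_{y\sim x}|\omega_{xy}||f_x||h_y|\le\|f\|\,\|h\|. \qedhere
\]
\end{proof}

Let $n_g(H)$ be the number of vertices of $H$ that lie on a cycle of length less than $g$.

\begin{theorem}\label{thm:circuit}
For every $\eps>0$ there is $g=g(d,\eps)$ such that every circuit $H$ satisfies
\[
d|V(H)|-|E(H)|\le\eps|V(H)|+2d\,n_g(H).
\]
\end{theorem}

\begin{proof}
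Let $s=|V(H)|$ and $\eps<1$. It is enough to prove the bound with $5d\eps$ in place of $\eps$.

\emph{Step 1: the placement.} At most $\eps s$ vertices have arity above $2d/\eps$. Take the $p_v$ independent and uniform in a ball of diameter $1$, so that $p$ is almost surely generic. Call $v$ \emph{regular} if $k(v)\le2d/\eps$ and, for all distinct neighbours $w_1,\dots,w_d$, the matrix with rows $p_{w_i}-p_v$ has smallest singular value at least $\eta$. Choose $\eta=\eta(d,\eps)\le\eps/(2d)$ so small that a vertex of arity at most $2d/\eps$ is regular with probability at least $1-\eps$. We can then fix a generic $p$ with at most $2\eps s$ irregular vertices. Set
\[
L:=\lceil1/\eps\rceil,\qquad\alpha:=\eps(\eta^3/4)^L,\qquad g:=\lceil8L\sqrt d\,\eta^{-4}\alpha^{-2}\rceil .
\]
Call $v$ \emph{good} if it is regular and lies on no cycle shorter than $g$, and \emph{bad} otherwise.

At a good vertex, order the neighbours so that $|\omega_{vw_1}|\ge|\omega_{vw_2}|\ge\cdots$. Separating the first $d$ terms of the equilibrium condition from the others gives $\eta|\omega_{vw_1}|\le\eta^{-1}|\omega_{vw_{d+1}}|$. Since also $\bar\omega_v\le\eta^{-1}|\omega_{vw_1}|$, we get
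\begin{equation}\label{eq:strong}
|\omega_{vw_i}|\ge\eta^3\bar\omega_v\qquad(1\le i\le d+1).
\end{equation}

\emph{Step 2: evaluation vectors.} Let $\kappa_v\in K$ be defined by $\langle f,\kappa_v\rangle=f_v$ for all $f\in K$. It is non-zero because $K$ contains the constants. Put $a_v:=\bar\omega_v\|\kappa_v\|^2$. The value of $\kappa_v$ at $v$ is $\|\kappa_v\|^2$, so $\|\kappa_v\|^2\ge\bar\omega_v\|\kappa_v\|^4$ and $a_v\le1$.

Give the space $F$ of flexes the squared norm $\sum_v\bar\omega_v|u_v|^2$. By Lemma~\ref{lem:kernel}, a unit flex $u=(u^1,\dots,u^d)$ defines a linear map $f\mapsto(\langle u^i,f\rangle)_{i\le d}$ from $K$ to $\R^d$. This map has norm at most $1$ and sends $\kappa_v$ to $u_v$.

We claim that if $v$ is good and $\bar\omega_v|u_v|^2\ge\alpha$, then at least two neighbours $w$ of $v$ satisfy
\begin{equation}\label{eq:step}
\|\kappa_w-\kappa_v\|\le\frac{\|\kappa_v\|}{4L},\qquad
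\bar\omega_w|u_w|^2\ge\frac{\eta^3}{4}\,\bar\omega_v|u_v|^2 .
\end{equation}
The hypothesis gives $a_v\ge\alpha$ and $\sqrt\alpha\,\|\kappa_v\|\le|u_v|\le\|\kappa_v\|$. Among any $d$ neighbours there is one with $|\langle p_w-p_v,u_v\rangle|\ge\eta|u_v|/\sqrt d$. So at least two of $w_1,\dots,w_{d+1}$ have this property. Let $w$ be one of them, and write $\kappa_w=t\kappa_v+h$ with $h\perp\kappa_v$. Then $h_v=0$ and $h_w=\|h\|^2$. Lemma~\ref{lem:wronskian} with $f=\kappa_v$, together with \eqref{eq:strong}, gives
\[
\|h\|\le\frac{1}{g|\omega_{vw}|\,\|\kappa_v\|}\le\frac{\|\kappa_v\|}{g\eta^3\alpha}.
\]
We have $|u_w-tu_v|\le\|h\|$ and $\langle p_w-p_v,u_w-u_v\rangle=0$. Hence $|t-1|\,\eta|u_v|/\sqrt d\le\|h\|$, and
\[
\|\kappa_w-\kappa_v\|\le\Big(1+\frac{\sqrt d}{\eta\sqrt\alpha}\Big)\|h\|
\le\frac{2\sqrt d}{g\eta^4\alpha^2}\,|u_v|\le\frac{|u_v|}{4L}.
\]
This proves the first half of \eqref{eq:step} and shows that $|u_w|\ge|u_v|/2$. The second half follows from $\bar\omega_w\ge|\omega_{vw}|\ge\eta^3\bar\omega_v$.

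\emph{Step 3: walks.} Call $v$ \emph{heavy} if $\bar\omega_v|u_v|^2\ge\eps$ for some unit flex $u$. Starting from a heavy vertex $v$, use \eqref{eq:step} with this $u$ to build a non-backtracking walk, stopped at the first bad vertex or after $L$ steps. The choice of $\alpha$ ensures that the claim applies at each step. Since $g>L$, the walk either contains a bad vertex or visits more than $L$ distinct vertices.

Every vertex $w$ of the walk satisfies $\|\kappa_w-\kappa_v\|\le(e^{1/4}-1)\|\kappa_v\|\le\frac12\|\kappa_v\|$, so the angle between $\kappa_v$ and $\kappa_w$ is at most $\pi/6$. Thus, for each fixed $w$,
\[
\sum_{v:\ w\text{ is on the walk of }v}a_v\le\frac43\sum_v\bar\omega_v\frac{\langle\kappa_w,\kappa_v\rangle^2}{\|\kappa_w\|^2}=\frac43 .
\]
Sum this over the bad vertices $w$, and then over all $w$ with weight $1/L$. We obtain
\[
\sum_{v\text{ heavy}}a_v\le\frac43\Big(2\eps s+n_g(H)+\frac sL\Big)\le4\eps s+2n_g(H).
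\]

\emph{Step 4: the dimension.} Let $(u^{(j)})$ be an orthonormal basis of $F$. The map $u\mapsto u_v$ has rank at most $d$, so $\sum_j|u^{(j)}_v|^2$ is at most $d$ times the maximum of $|u_v|^2$ over unit flexes. Therefore
\[
\dim F=\sum_v\bar\omega_v\sum_j|u_v^{(j)}|^2\le d\Big(\eps s+\sum_{v\text{ heavy}}a_v\Big)\le5d\eps s+2d\,n_g(H).
\]
Since $\dim F=ds-|E(H)|+1$, the proof is complete.
\end{proof}

\section{Multi-indices}\label{sec:multi}

We now pass from graphs to monomials and collect the information on subgraphs that can be read from a monomial.

\subsection{Correspondence between multi-indices and graphs}

A \emph{diagram} is a set of vertices carrying half-edges, together with a pairing of all the half-edges. Loops and multiple edges are allowed. Following \cite{BH}, a \emph{multi-index} is a monomial $z^\beta=\prod_kz_k^{\beta(k)}$, and we set
\[
\Phi(\Gamma):=\prod_vz_{k(v)},\qquad
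S(z^\beta):=\prod_k\beta(k)!\,(k!)^{\beta(k)},\qquad
\CP(z^\beta):=\sum_{\Phi(\Gamma)=z^\beta}\frac{S(z^\beta)}{|\mathrm{Aut}\,\Gamma|}\,\Gamma .
\]
The sum runs over isomorphism classes. We write $n=\sum_k\beta(k)$ and $2m=\sum_kk\beta(k)$.

The symmetry group of the unpaired vertices has order $S(z^\beta)$. By the orbit--stabiliser theorem, the coefficient of $\Gamma$ in $\CP(z^\beta)$ is the number of pairings that produce $\Gamma$ \cite[Section 4.1]{BH}. Thus $\CP(z^\beta)/(2m-1)!!$ is a probability measure $\PP_\beta$. It is the configuration model of \cite{Bol}, a connection already suggested in \cite{BH}. The number of graphs on $[n]$ with multi-index $z^\beta$ equals
\begin{equation}\label{eq:fibre}
\frac{n!\,(2m-1)!!}{S(z^\beta)}\ \PP_\beta(\text{simple}).
\end{equation}

Let $\mu^*$ be the law $\mu^*_k=\lambda^k/(k!\,Q(\lambda))$ on $\{k>d\}$. Its mean is $2d$.

\begin{definition}
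Let $\mu$ be either $\mu^*$ or the point mass at $2d$. A sequence of multi-indices $z^{\beta_n}$ with $n$ vertices and an even number of half-edges is \emph{critical}, with law $\mu$ and constant $M$, if
\[
\beta_n(k)=0\ \text{ for }k\le d,\qquad \beta_n(k)/n\to\mu_k\ \text{ for all }k,\qquad \sum_k2^k\beta_n(k)\le Mn .
\]
We denote by $G_n$ a uniform graph on $[n]$ with multi-index $z^{\beta_n}$.
\end{definition}

Along such a sequence $m/n\to d$. Put $\hat\mu_k:=(k+1)\mu_{k+1}/(2d)$ and $\nu:=\sum_kk\hat\mu_k$. We quote two standard results.
\begin{itemize}
\item[(F1)] $\PP_{\beta_n}(\text{simple})\to e^{-\nu/2-\nu^2/4}$ \cite{Bol,Jan}. Hence whatever holds whp under $\PP_{\beta_n}$ holds whp for $G_n$.
\item[(F2)] Let $T$ consist of an oriented edge with an independent Galton--Watson tree of offspring law $\hat\mu$ at each end. For any bounded function of the ball of fixed radius around an oriented edge, its average over the oriented edges of $G_n$ converges in probability to its mean at the root edge of $T$ \cite[Chapter 4]{Hof}.
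\end{itemize}

For $\mu=\mu^*$ the constants are explicit. We have $Q'(t)=Q(t)+t^d/d!$ and $Q(\lambda)=\sigma Q'(\lambda)$, so
\begin{equation}\label{eq:constants}
\hat\mu_d=\frac{\lambda^d}{d!\,Q'(\lambda)}=1-\sigma,\qquad
\nu=\frac{\lambda Q''(\lambda)}{Q'(\lambda)}=2d-\theta,\qquad
\mathrm{Var}(\mu^*)=2d(1-\theta).
\end{equation}
The first and last identities show that $0<\theta<1$. For both choices of $\mu$ we thus have
\begin{equation}\label{eq:subcritical}
\tfrac12(d+1)\mu_{d+1}=d\hat\mu_d<1 .
\end{equation}

Let $\CC(n,m)$ be the set of graphs on $[n]$ with $m$ edges and all arities at least $d+1$. The formula below is a special case of \cite{PW1}.

\begin{lemma}\label{lem:cores}
Let $\nu=2d-\theta$ and $\rho:=\big(d!\,e^d\sigma^{d-1}(1-\sigma)\big)^{-1}$. For each fixed integer $j$,
\[
|\CC(n,dn-j)|\sim\frac{e^{-\nu/2-\nu^2/4}}{\sqrt{2\pi d(1-\theta)n}}\Big(\frac{\lambda^2}{2dn}\Big)^{j}\rho^n\,n^{dn}.
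\]
Let $M=1+\sum_k2^k\mu_k^*$. A property that holds whp for $G_n$ along every critical sequence with law $\mu^*$ and constant $M$ holds whp for a uniform element of $\CC(n,dn-j)$.
\end{lemma}

\begin{proof}
Put $m=dn-j$. Over the multi-indices of $\CC(n,m)$, the weight $n!/S(z^\beta)$ equals $Q(\lambda)^n\lambda^{-2m}$ times the probability that $n$ independent arities of law $\mu^*$ have multi-index $z^\beta$. By the local limit theorem, these arities add up to $2m$ with probability $\sim(4\pi d(1-\theta)n)^{-1/2}$.

By Chebyshev's inequality, a fixed deviation of $\beta(k)/n$ or of $\sum_k2^k\beta(k)/n$ from its mean has probability $O(1/n)$. This is still $o(1)$ after conditioning on the sum. So there are sets $\mathcal B_n$ of multi-indices carrying a proportion $1-o(1)$ of the weight, such that every sequence chosen from them is critical. By \eqref{eq:fibre} and (F1),
\[
|\CC(n,m)|\sim(2m-1)!!\ \frac{Q(\lambda)^n\lambda^{-2m}}{\sqrt{4\pi d(1-\theta)n}}\ e^{-\nu/2-\nu^2/4},
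\]
and almost all these graphs have their multi-index in $\mathcal B_n$. The second assertion follows by choosing the worst element of each $\mathcal B_n$. For the first, use $(2m-1)!!\sim\sqrt2\,(2dn/e)^{dn}(2dn)^{-j}$ and the identity $(2d/e)^dQ(\lambda)\lambda^{-2d}=\rho$, which follows from \eqref{eq:constants}.
\end{proof}

\subsection{Extraction of subdiagrams}

A \emph{subdiagram} $\bar\Gamma\subset\Gamma$ is a non-empty set of edges together with their ends. If $v$ has arity $i(v)$ in $\bar\Gamma$ and $k(v)$ in $\Gamma$, we record both numbers and put $\Phi(\bar\Gamma,\Gamma):=\prod_{v\in\bar\Gamma}z_{k(v),i(v)}$. On multi-indices, define the multiplicative map
\[
\Delta z_k:=1+\sum_{i=1}^k\binom ki z_{k,i}.
\]
Let $\Delta_jz^\beta$ be the part of $\Delta z^\beta$ in which the second indices add up to $2j$. The next statement is a variant of the commutation between $\CP$ and extraction proved in \cite[Section 4.2]{BH}. Here the contracted diagram is forgotten and the legs of the extracted one are kept.

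\begin{proposition}\label{prop:extraction}
For $1\le j\le m$,
\[
\E_\beta\sum_{\bar\Gamma\subset\Gamma,\ |E(\bar\Gamma)|=j}\Phi(\bar\Gamma,\Gamma)=\binom mj\binom{2m}{2j}^{-1}\Delta_jz^\beta .
\]
\end{proposition}

\begin{proof}
The expansion of $\Delta_jz^\beta$ has one term for each set of $2j$ half-edges. Such a set forms a subdiagram exactly when it is paired within itself. This has probability $(2j-1)!!\,(2m-2j-1)!!/(2m-1)!!$, which is the stated ratio.
\end{proof}

A \emph{rule} is a set $\mathcal R$ of pairs $(k,i)$ with $1\le i\le k$. A subdiagram obeys it if $(k(v),i(v))\in\mathcal R$ for all its vertices. Put
\[
F_{\mathcal R}(a):=\frac1n\sum_{(k,i)\in\mathcal R}\beta(k)\binom ki a^i .
\]

\begin{corollary}\label{cor:mean}
For $1\le s\le j<m$ and $a>0$, the mean number of subdiagrams with $s$ vertices and $j$ edges that obey $\mathcal R$ is at most
\[
\sqrt2\,\Big(\frac{nF_{\mathcal R}(a)}{a^2(m-j)}\Big)^s\Big(\frac{j}{a^2(m-j)}\Big)^{j-s}.
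\]
\end{corollary}

\begin{proof}
The relevant coefficients of $\Delta_jz^\beta$ add up to at most $a^{-2j}(nF_{\mathcal R}(a))^s/s!$. The ratio in Proposition~\ref{prop:extraction} is at most $(2j-1)!!/(2m-2j)^j$. Now use $(2j-1)!!\le\sqrt2(2j/e)^j$, $s!\ge(s/e)^s$ and $(j/s)^s\le e^{j-s}$.
\end{proof}

We deduce four estimates, of a kind familiar for random graphs.

\begin{proposition}\label{prop:small}
Along a critical sequence there is $\delta_0=\delta_0(d,\mu,M)>0$ such that the following hold whp in $G_n$.
\begin{itemize}
\item[(a)] Every non-empty set $X$ with $|X|\le\delta_0n$ has $e(X)<\frac32|X|$.
\item[(b)] If $|Z|\le\delta_0n$ and each vertex of $Z$ has at most $d-1$ neighbours outside $Z$, then each vertex of $Z$ has exactly $2$ neighbours inside $Z$ and $d-1$ outside.
\item[(c)] For any fixed $g$, we have $n_g(G_n)\le\sqrt n$.
\item[(d)] For any fixed $\delta>0$ and a suitable $c=c(d,\delta)>0$, every $X$ with $\delta n\le|X|\le(1-\delta)n$ has $\partial X\ge cn$.
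\end{itemize}
\end{proposition}

\begin{proof}
By (F1) we may work under $\PP_{\beta_n}$. In (a), (b) and (c) we only meet $j\le2s\le2\delta_0n$, so we may assume $m-j\ge n$.

(a) A counterexample contains a minimal subdiagram with $j\ge3s/2$, and by minimality $j=\lceil3s/2\rceil$. Apply Corollary~\ref{cor:mean} with the full rule and $a=1$. The mean number of such subdiagrams is at most $\sqrt2\sum_{s\le\delta_0n}(M\sqrt{2s/n})^s$. This tends to $0$ if $M\sqrt{2\delta_0}\le1/2$.

(b) The edges inside $Z$ obey the rule $i\ge k-d+1$. In particular $i\ge2$, with equality only if $k=d+1$. It therefore suffices to exclude $j>s$, and by (a) we may assume $j<3s/2$. For $a\le1$,
\[
\frac{F_{\mathcal R}(a)}{a^2}\le\frac{\beta_n(d+1)}{n}\binom{d+1}{2}+Ma .
\]
By \eqref{eq:subcritical} we can fix $a$, and then $\delta_0$, so that for large $n$ the first bracket in Corollary~\ref{cor:mean} is at most some $b<1$, and the second is at most $2s/(a^2n)\le1/2$. The sum over $j>s$ and over $s$ is at most $\sqrt2\sum_sb^s\,4s/(a^2n)=O(1/n)$.

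(c) With $j=s$ and $a=1$, the mean number of cycles of length $s$ is at most $\sqrt2M^s$.

(d) Let $\CH(x)=-x\log x-(1-x)\log(1-x)$. The sets in question carry $2mx$ half-edges, with $x$ bounded away from $0$ and $1$. For $k\ge3$ we have $1+a^k\le(1+a^3)^{k/3}$. Taking $a^3=x/(1-x)$, the number of sets with a given $x$ is at most
\[
a^{-2mx}\prod_k(1+a^k)^{\beta_n(k)}\le e^{2m\CH(x)/3}.
\]
If $\partial X=2my$, then after discarding $2my$ half-edges of $X$, the remaining $2j=2m(x-y)$ are paired among themselves. There are at most $e^{2m\CH(y)}$ ways to discard, and $\binom mj\binom{2m}{2j}^{-1}\le\binom mj^{-1}\le(m+1)e^{-m\CH(x-y)}$. The exponent $\frac23\CH(x)+2\CH(y)-\CH(x-y)$ is uniformly negative for small $y$. A union bound over the $O(n^2)$ values of $(x,y)$ finishes the proof.
\end{proof}

\subsection{The potential of a multi-index}

To treat subgraphs of linear size, we attach to the limiting law $\mu$ the functions
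\[
\Psi(q):=\sum_k\hat\mu_k\,\PP\big(\mathrm{Bin}(k,q)\ge d\big),\qquad U(q):=\frac{q^2}{2}-\int_0^q\Psi(t)\,dt,\qquad 0\le q\le1 .
\]
Potentials of this type also govern orientability thresholds \cite{Lel}.

\begin{lemma}\label{lem:potential}
Both $U$ and $U'$ vanish at $0$ and $1$, and $U>0$ on $(0,1)$.
\end{lemma}

\begin{proof}
The law $\hat\mu$ is supported on $\{k\ge d\}$, so $\Psi(0)=0$ and $\Psi(1)=1$. Moreover,
\[
\int_0^1\Psi=\sum_k\hat\mu_k\frac{k+1-d}{k+1}=\frac1{2d}\sum_k\mu_k(k-d)=\frac12 .
\]
This gives the boundary values. The derivative $\Psi'$ is a positive multiple of $q^{d-1}(1-q)^{d-1}$ for the point mass, and of $q^{d-1}e^{-\lambda q}$ for $\mu^*$, by Poisson thinning. Both functions are strictly log-concave, so $U''=1-\Psi'$ has at most two zeros in $(0,1)$. By Rolle's theorem, a zero of $U$ in $(0,1)$ would produce three. Since $U''(0)=1$, the sign of $U$ is positive.
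\end{proof}

Let $\zeta$ be a random variable with density $\frac12e^{-|x|}$.

\begin{lemma}\label{lem:fixed}
There is a real random variable $\xi$ with the following property. If $k$ has law $\hat\mu$, the $\xi_i$ are copies of $\xi$, the $\zeta_i$ are copies of $\zeta$, and all are independent, then the $d$-th largest of $\xi_1+\zeta_1,\dots,\xi_k+\zeta_k$ has the law of $\xi$.
\end{lemma}

\begin{proof}
Solve $\chi'=-\sqrt{2U(\chi)}$ with $\chi(0)=1/2$. By Lemma~\ref{lem:potential}, $0<U(q)\le C\min(q,1-q)^2$ on $(0,1)$. So $\chi$ is defined on $\R$, takes values in $(0,1)$ and decreases from $1$ to $0$. It satisfies $\chi''=U'(\chi)$, that is, $\chi-\chi''=\Psi(\chi)$. The only bounded solution of $y''=y$ is zero, hence $\chi=\frac12e^{-|\cdot|}*\Psi(\chi)$.

Define $\xi$ by $\PP(\xi>x)=\Psi(\chi(x))$. Then $\PP(\xi_i+\zeta_i>x)=\chi(x)$, so the $d$-th largest of these sums exceeds $x$ with probability $\Psi(\chi(x))$.
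\end{proof}

\section{Rigidity through multi-indices}\label{sec:rigidity}

We first show that circuits are almost spanning, then deduce rigidity, and finally carry out the enumeration.

\subsection{Subgraphs of small degree}

In the next proof we share each edge between its ends so that every vertex receives about $d$ and few shares are small. Building such an assignment from a distributional fixed point is an idea of Aldous \cite{Ald}. Its relation to dense subgraphs is studied in \cite{AS}.

\begin{proposition}\label{prop:gap}
Along a critical sequence, for every $c>0$ there is $\eps>0$ such that whp every set $X$ with $e(X)\ge d|X|-\eps n$ in $G_n$ has $\partial X<cn$.
\end{proposition}

\begin{proof}
In a graph with all arities at least $d+1$, attach laws $\Lambda_r(v,w)$ on $\R$ to the oriented edges as follows. The law $\Lambda_0(v,w)$ is that of $\xi$. The law $\Lambda_{r+1}(v,w)$ is that of the $d$-th largest of the variables $\xi_x+\zeta_x$, where $x$ runs over the neighbours of $v$ other than $w$ and $\xi_x\sim\Lambda_r(x,v)$. Here and below all variables are independent, given the graph. Define
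\[
\mathsf s_{r,r'}(v,w):=\PP(\xi'+\zeta>\xi''),\qquad \xi'\sim\Lambda_r(w,v),\quad\xi''\sim\Lambda_{r'}(v,w).
\]
Then
\begin{equation}\label{eq:shares}
\mathsf s_{r,r}(v,w)+\mathsf s_{r,r}(w,v)=1,\qquad\sum_{w\sim v}\mathsf s_{r,r+1}(v,w)=d .
\end{equation}
The first identity holds because $\zeta$ is symmetric and has no atoms. For the second, draw $\xi_x+\zeta_x$ for all neighbours $x$ of $v$. Then $\mathsf s_{r,r+1}(v,w)$ is the probability that the variable indexed by $w$ is among the $d$ largest.

Evaluate these quantities at the root edge of the tree $T$ of (F2). The recursion for $\Lambda_r$ is multilinear in the laws coming from independent subtrees. By Lemma~\ref{lem:fixed} and induction, the conditional mean of $\Lambda_{r+1}$ given the first $r$ generations on its side is $\Lambda_r$. The two sides are independent, so $\mathsf s_{0,0},\mathsf s_{0,1},\mathsf s_{1,1},\mathsf s_{1,2},\dots$ is a bounded martingale. In particular
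\[
\E|\mathsf s_{r,r+1}-\mathsf s_{r,r}|\to0\qquad(r\to\infty).
\]
Moreover $\mathsf s_{r,r}=\E[Y\mid T]$, where $Y=\PP(\zeta>\xi''-\xi'\mid\xi',\xi'')>0$. After averaging over $T$, the variables $\xi'$ and $\xi''$ are independent copies of $\xi$, so the law of $Y$ does not depend on $r$. The conditional Markov inequality gives $\PP(\mathsf s_{r,r}<a)\le2\PP(Y<2a)$.

Choose $a>0$ with $4d\,\PP(Y<2a)<c/3$, and then $r$ with $2d\,\E|\mathsf s_{r,r+1}-\mathsf s_{r,r}|<ac/3$. By (F2), whp fewer than $cn/3$ oriented edges of $G_n$ have $\mathsf s_{r,r}<a$, and the sum of $|\mathsf s_{r,r+1}-\mathsf s_{r,r}|$ over all oriented edges is less than $acn/3$. On this event, \eqref{eq:shares} gives for every $X$
\[
d|X|=\sum_{v\in X}\sum_{w\sim v}\mathsf s_{r,r+1}(v,w)>e(X)+a\Big(\partial X-\frac{cn}3\Big)-\frac{acn}3 .
\]
The claim follows with $\eps=ac/3$.
\end{proof}

\begin{proposition}\label{prop:spanning}
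Along a critical sequence, for every $\gamma>0$, whp every circuit of $G_n$ contains all but at most $\gamma n$ of the edges.
\end{proposition}

\begin{proof}
Let $\delta=\min(\delta_0,\gamma/(d+2))$. Take $c$ from Proposition~\ref{prop:small}(d), and then $\eps\le\delta$ from Proposition~\ref{prop:gap}. Let $H$ be a circuit with vertex set $X$. Its arities are at least $3$, so $|X|>\delta n$ by Proposition~\ref{prop:small}(a). Theorem~\ref{thm:circuit} with $\eps/2$, together with Proposition~\ref{prop:small}(c), gives
\[
e(X)\ge|E(H)|\ge d|X|-\eps n .
\]
Hence $\partial X<cn$, which forces $|X|>(1-\delta)n$. Thus $|E(H)|\ge dn-(d+1)\delta n$, whereas $m=dn+o(n)$.
\end{proof}

\subsection{Almost all pairings are rigid}

The passage from a dense closure to a large cluster, with which the next proof begins, follows \cite{LNPR}.

\begin{proposition}\label{prop:absorb}
Along a critical sequence there is $\gamma_0=\gamma_0(d,\mu,M)>0$ such that whp the following holds: if at most $\gamma_0\binom n2$ pairs lie outside the closure of $G_n$, then $G_n$ is rigid.
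\end{proposition}

\begin{proof}
Take $\gamma_0=\delta_0/(2\tau)$ and assume (a) and (b) of Proposition~\ref{prop:small}. A uniform set of $d+1$ vertices is a cluster with probability at least $1-\tau\gamma_0$. So some set of $d$ vertices is extended to a cluster by each of at least $(1-\tau\gamma_0)(n-d)$ other vertices. By (R2), all these vertices together form a cluster. Let $C$ be a maximal cluster containing it, and let $Z$ be the complement of $C$. Then $|Z|\le\delta_0n/2$.

Suppose that $Z$ is non-empty. By (R2) and maximality, each vertex of $Z$ has at most $d-1$ neighbours in $C$. By (b), $Z$ contains a cycle $v_1,\dots,v_\ell$ in which each $v_i$ has a set $N_i$ of exactly $d-1$ neighbours in $C$. If all the $N_i$ were equal, the cycle and one vertex of $N_1$ would span $2\ell\ge\frac32(\ell+1)$ edges, contrary to (a). After relabelling, we may therefore choose $x\in N_\ell\setminus N_1$.

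Start from the complete graph on $C$. Add $v_1$ joined to $N_1\cup\{x\}$, and then $v_i$ joined to $N_i\cup\{v_{i-1}\}$ for $i=2,\dots,\ell-1$. Finally delete the edge $v_1x$ and add $v_\ell$ joined to $N_\ell\cup\{v_1,v_{\ell-1}\}$. The result is rigid by (R2) and (R3), and all its edges lie in the closure of $G_n$. This contradicts the maximality of $C$.
\end{proof}

\begin{theorem}\label{thm:core}
A uniform element of $\CC(n,dn-\tau)$ is whp minimally rigid.
\end{theorem}

\begin{proof}
Put $m=dn-\tau$. By Lemma~\ref{lem:cores}, Propositions~\ref{prop:spanning} and~\ref{prop:absorb} apply to $\CC(n,m)$ and to $\CC(n,m+1)$. We count the pairs $(G,f)$ in which $G\in\CC(n,m)$ is dependent and $f$ lies outside its closure.

Such a pair is determined by $(G+f,f)$. The graph $G+f\in\CC(n,m+1)$ contains a circuit, and $f$ belongs to none of its circuits. By Proposition~\ref{prop:spanning}, the number of pairs is at most $(\gamma n+o(n))|\CC(n,m+1)|$ for every $\gamma>0$. By Lemma~\ref{lem:cores}, $|\CC(n,m+1)|=O(n)|\CC(n,m)|$. So there are $o(n^2)|\CC(n,m)|$ pairs.

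By Markov's inequality, whp either $G$ is independent, or at most $\gamma_0\binom n2$ pairs lie outside its closure. In the second case Proposition~\ref{prop:absorb} shows that $G$ is rigid. As $G$ has exactly $dn-\tau$ edges, it is minimally rigid in both cases, by (R1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:regular}]
First let $r=2d$. The sequence $z_{2d}^n$ is critical. Let $N$ be the number of $2d$-regular graphs on $[n]$. We count the tuples $(G,v,v',w,w')$ in which $vv'$ and $ww'$ are edges of such a graph $G$, the vertices $v,w$ are at distance at least $4$, and $vw$ lies outside the closure of $G$.

The graph $G'=G-vv'-ww'+vw+v'w'$ is simple and $2d$-regular, and together with the four vertices it determines $G$. The graph $G'-v'w'$ has $dn-1>dn-\tau$ edges, so it contains a circuit. The edge $vw$ belongs to none of its circuits, since all its other edges are edges of $G$. By Proposition~\ref{prop:spanning}, for all but $o(N)$ graphs $G'$, each choice of $(v',w')$ leaves at most $2\gamma n$ choices of $(v,w)$. As $\gamma$ is arbitrary, there are $o(n^2)N$ tuples.

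Only $O(n)$ pairs of vertices are at distance at most $3$. Hence the mean number of pairs outside the closure is $o(n^2)$, and Proposition~\ref{prop:absorb} applies.

For $r>2d$, the uniform $r$-regular graph is contiguous to the union of independent uniform $2d$-regular and $(r-2d)$-regular graphs conditioned to be edge-disjoint, and the probability of this conditioning is bounded away from zero \cite[Section 4]{Wor}. Since adding edges preserves rigidity, the result follows.
\end{proof}

\subsection{The enumeration}

As in the count of connected graphs in \cite{PW2}, we split a graph into its core and the part that is peeled off. Fix a set of $s$ vertices in $[n]$, with $d\le s\le n$. An \emph{extension} of this set assigns to each of the other $n-s$ vertices arcs towards $d$ distinct further vertices, in such a way that no directed cycle is formed. Let $J(n,s)$ be the number of extensions, and put $x_*:=1-1/d$. Since $0<\theta<1$, we have $x_*<\sigma<1$.

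\begin{lemma}\label{lem:extensions}
We always have $J(n,s)\le(n^d/d!)^{n-s}$. If $s/n\to\sigma$, then
\begin{equation}\label{eq:J1}
J(n,s)\sim(1-\theta)\,e^{\theta-\tau(1-\sigma)}\,(n^d/d!)^{n-s}.
\end{equation}
If $d\le s\le x_*n$, then for a constant $C=C(d)$,
\begin{equation}\label{eq:J2}
J(n,s)\le C\Big(\frac{n-s}{(d-1)!}\Big)^{n-s}(n!)^{d-1}e^{ds}\Big(\frac{x_*}{s}\Big)^{(d-1)s}.
\end{equation}
\end{lemma}

\begin{proof}
Without the condition on cycles there are $\binom{n-1}{d}^{n-s}$ choices, which gives the first bound. If $s/n\to\sigma$, this number is asymptotic to $e^{-\tau(1-\sigma)}(n^d/d!)^{n-s}$.

Make the choices uniformly. The mean number of directed cycles of length $\ell\ge2$ tends to $\theta^\ell/\ell$ and is at most $(d(n-s)/(n-1))^\ell$, which is uniformly summable because $\theta<1$. In a joint factorial moment, disjoint cycles give asymptotically the product of the means. Distinct cycles that overlap have more arcs than vertices and contribute $O(1/n)$. So the cycle counts converge to independent Poisson variables, and there is no cycle with probability tending to $\exp(-\sum_{\ell\ge2}\theta^\ell/\ell)=(1-\theta)e^\theta$. This proves \eqref{eq:J1}.

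For \eqref{eq:J2} we use an encoding of parking function type, as in \cite{Pri}. Give the fixed vertices the ranks $1,\dots,s$ in increasing order. Then repeatedly give the next rank to the smallest unranked vertex all of whose out-neighbours are ranked. Let $B_v\subset[n]$ be the set of ranks of the out-neighbours of $v$. The ranking can be rerun from the family $(B_v)$, so this family determines the extension. Also, $\max B_v$ is less than the rank of $v$. For any positive non-increasing $\psi$ we thus have $\prod_v\psi(\max B_v)\ge\prod_{t>s}\psi(t)$, and summing over all families gives
\[
J(n,s)\le\Big(\sum_{t=1}^n\binom{t-1}{d-1}\psi(t)\Big)^{n-s}\prod_{t=s+1}^n\psi(t)^{-1}.
\]
Take $\psi(t)=\max(t,t_0)^{1-d}$ with $t_0=\lfloor s/x_*\rfloor\in[s,n]$. The sum is at most
\[
\frac{t_0}{d!}+\frac{n-t_0}{(d-1)!}\le\frac{n-s+1}{(d-1)!}.
\]
The product equals $(t_0^{t_0-s}n!/t_0!)^{d-1}$, which is at most $(t_0^{-s}e^{t_0}n!)^{d-1}$. Finally $(d-1)t_0\le ds$ and $t_0^{-s}\le e\,(x_*/s)^s$.
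\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Put $\CC_s:=\CC(s,ds-\tau)$ for $s>d$, let $\CC_d$ consist of the complete graph on $[d]$, and set
\[
T_s:=\binom ns\,|\CC_s|\,J(n,s).
\]

\emph{Upper bound.} A Maxwell graph on more than $d$ vertices has all arities at least $d$, and deleting a vertex of arity $d$ leaves a Maxwell graph. Repeating such deletions, we reach a copy of a graph in some $\CC_s$. Orienting the removed edges away from the deleted vertices gives an extension. Hence $I_n\le M_n\le\sum_{s\ge d}T_s$.

\emph{Lower bound.} Take a minimally rigid graph in $\CC_s$ with $s>d$, place it on $s$ vertices of $[n]$, and add the edges of an extension. The result is minimally rigid by (R2). It determines the initial graph, which is its largest subgraph with all arities at least $d+1$. It also determines the extension, because two orientations with the same out-degrees differ on a union of directed cycles. By Theorem~\ref{thm:core}, $I_n\ge(1-o(1))\sum_{s\ge x_*n}T_s$.

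\emph{The exponential order.} Write $x=s/n$ and
\[
b(x):=\frac{x^{d-1}(1-x)}{\sigma^{d-1}(1-\sigma)},\qquad
\varphi(x):=\CH(x)+dx\log x+x\log(d!\rho)=x\log b(x)-\log(1-x)-dx .
\]
Then $\varphi'=\log b$, and $b$ is strictly decreasing on $[x_*,1]$. So on this interval $\varphi$ is strictly concave and has its maximum at $\sigma$, with
\[
\frac{e^{\varphi(\sigma)}}{d!}=c_d,\qquad\varphi''(\sigma)=-\frac{1-\theta}{\sigma(1-\sigma)} .
\]
We have $\binom ns\le e^{n\CH(x)}$, and $|\CC_s|\le C\rho^ss^{ds}$ by Lemma~\ref{lem:cores}. The first bound of Lemma~\ref{lem:extensions} gives $T_s\le C(n^d/d!)^ne^{n\varphi(x)}$. For $x\le x_*$, we use \eqref{eq:J2} and $b(x_*)>1$ instead, and obtain
\[
T_s\le n^{O(1)}\Big(\frac{n^d}{d!}\Big)^n\big(d\,e^{1-d}\big)^n\,b(x_*)^s\le n^{O(1)}\Big(\frac{n^d}{d!}\Big)^ne^{n\varphi(x_*)} .
\]
Therefore the terms with $|x-\sigma|>n^{-2/5}$ add up to at most $c_d^{\,n}n^{dn}e^{-cn^{1/5}}$, for some $c>0$ and large $n$.

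\emph{The constant.} Uniformly for $|x-\sigma|\le n^{-2/5}$, Stirling's formula, Lemma~\ref{lem:cores}, \eqref{eq:J1} and $2d\sigma=\lambda$ give
\[
T_s\sim\Big(\frac{n^d}{d!}\Big)^n\frac{e^{n\varphi(x)}}{\sqrt{2\pi\sigma(1-\sigma)n}}\cdot
\frac{e^{-\nu/2-\nu^2/4}}{\sqrt{\pi\lambda(1-\theta)n}}\Big(\frac\lambda n\Big)^\tau\cdot(1-\theta)\,e^{\theta-\tau(1-\sigma)} .
\]
Over this range, the sum of $e^{n(\varphi(x)-\varphi(\sigma))}$ is asymptotic to $\sqrt{2\pi\sigma(1-\sigma)n/(1-\theta)}$. The upper and lower bounds are thus both asymptotic to
\[
c_d^{\,n}\,n^{dn-\tau-1/2}\,\frac{\lambda^{\tau-1/2}}{\sqrt\pi}\exp\Big(\theta-\tau(1-\sigma)-\frac\nu2-\frac{\nu^2}4\Big).
\]
Substituting $\nu=2d-\theta$ and $\tau(1-\sigma)=(d+1)\theta/2$ yields the constant $A_d$.
\end{proof}

\begin{remark}
The proof gives no rate of convergence, and it does not decide whether an individual Maxwell graph is rigid. The characterisation problem for $d\ge3$ remains open.
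\end{remark}

\section{Example: dimensions two and three}\label{sec:example}

\subsection{The constants}

Solving $\lambda Q'(\lambda)=2dQ(\lambda)$ gives the following rounded values.
\begin{center}
\begin{tabular}{cccccc}
\toprule
$d$&$\lambda$&$\sigma$&$c_d$&$A_d$&$dn-\tau-1/2$\\
\midrule
$2$&$2.688$&$0.672$&$0.3976$&$0.055$&$2n-7/2$\\
$3$&$5.071$&$0.845$&$0.0853$&$0.079$&$3n-13/2$\\
\bottomrule
\end{tabular}
\end{center}
The first line counts labelled Laman graphs. The total number of graphs on $[n]$ with $dn-\tau$ edges has order $(e/2d)^{dn}n^{dn-\tau-1/2}$. The proportion of them that are rigid therefore decays geometrically with ratio $c_d(2d/e)^d$, which is about $0.861$ in the plane and $0.917$ in space. The proof of Theorem~\ref{thm:count} also shows that peeling a uniform minimally rigid graph whp leaves $(\sigma+o(1))n$ vertices.

\subsection{A multi-index with rigid and flexible pairings}\label{sec:banana}

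Let $d=3$. Take a $2$-regular graph on six vertices and join all of them to two further vertices. The result has multi-index $z_4^6z_6^2$, and its degree is $24-18-6=0$.

If the six vertices form a hexagon, we obtain a triangulated sphere, which is minimally rigid \cite{Glu}. If they form two triangles, we obtain the double banana. It is a Maxwell graph, but its two halves can rotate independently about the line through the two added vertices. It is also a circuit. Every vertex of it lies on a triangle, so Theorem~\ref{thm:circuit} puts no constraint on it. Theorem~\ref{thm:count} shows that this obstruction and all others together affect a vanishing proportion of large Maxwell graphs.

\end{document}
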